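\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\H{{\mathbb{H}}}
\def\R{{\mathbb{R}}}
\def\S{{\mathbb{S}}}
\def\HH{{\mathcal{H}}}
\def\EE{{\mathcal{E}}}
\def\ep{\epsilon}
\def\wto{\rightharpoonup}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sh}{sh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution on hyperbolic space]{Focusing wave flows on hyperbolic space: soliton resolution without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the focusing shifted wave equations
\begin{equation*}
(\partial_t^2-\Delta-1)u=|u|^{p-1}u
\end{equation*}
on the hyperbolic space $\H^3$, for all $p\in(1,3]$, with no restriction on the symmetry or the size of the data. A solution that stays bounded in the energy space splits, as $t\to\infty$, into a free wave and finitely many widely separated static solutions. We also prove that blow-up for the cubic wave equation on $\R^3$ is asymptotically self-similar at every non-characteristic point. The proofs rest on dispersive estimates of Kunze--Stein type and on a Carleman inequality whose weight is linear in the distance function.
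\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{Intro}

This paper concerns the long-time behavior of large real solutions of
\begin{equation}\label{eq1}
\begin{cases}
&(\partial_t^2+L)u=F(u):=|u|^{p-1}u;\\
&(u,\partial_tu)(0)=(\phi_0,\phi_1),
\end{cases}
\qquad L=-\Delta-1,
\end{equation}
on the hyperbolic space $\H^3$, for $p\in(1,3]$. The operator $L$ has spectrum $[0,\infty)$, and $P=\partial_t^2+L$ is the conformally invariant wave operator on $\R\times\H^3$.

The soliton resolution conjecture predicts that a bounded global solution of a focusing dispersive equation decouples into solitons and a free wave. For the energy-critical wave equation on Euclidean spaces it is a theorem in the radial case, see \cite{DKM1, DKM2, JL} and the references therein. Without symmetry, Duyckaerts, Jia, Kenig and Merle \cite{DJKM} obtained the decomposition along one sequence of times. For subcritical powers there are results with a damping term \cite{Fe, BRS}. For undamped subcritical Schr\"odinger equations in high dimensions Tao \cite{Tao} constructed a compact attractor, whose elements are not known to be solitons.

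On hyperbolic spaces, Ionescu and Staffilani \cite{IS} showed that the geometry at infinity gives large data scattering for defocusing Schr\"odinger equations with arbitrarily small powers; see \cite{ZZZ} for recent work on the energy-critical power. Dispersive estimates for $P$ are proved in \cite{Ta, APV}, and large data scattering for the defocusing version of \eqref{eq1} is studied by Shen and Staffilani \cite{SS}. In the focusing case, scattering is known for radial data below the ground state, see \cite{Sh} for the energy-critical wave equation and \cite{BD} for Schr\"odinger equations. Lawrie, Oh and Shahshahani \cite{LOS} proved soliton resolution for equivariant wave maps $\R\times\H^2\to\H^2$ with a restriction on the boundary value. Here we treat \eqref{eq1} at all energies, for all sequences of times, and without symmetry.

Let $\HH$ be the completion of $C_0^\infty(\H^3)$ in the norm $\|u\|_{\HH}^2=\int(|\nabla u|^2-u^2)\,d\mu$. Let $\EE=\HH\times L^2$ and $\vec u=(u,\partial_tu)$, and let $W(t)$ be the unitary group on $\EE$ associated with $P$. A \emph{solution} on an interval $I$ is a function $\vec u\in C(I:\EE)$ such that
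\begin{equation}\label{duh}
\vec u(t)=W(t-t_0)\vec u(t_0)+\int_{t_0}^tW(t-s)(0,F(u(s)))\,ds,\qquad t,t_0\in I.
\end{equation}
The map $F:\HH\to L^2$ is locally Lipschitz, so \eqref{eq1} is locally well-posed in $\EE$. Solutions conserve the energy
\begin{equation*}
E(u)=\frac12\|\vec u(t)\|_{\EE}^2-\frac1{p+1}\int_{\H^3}|u(t)|^{p+1}\,d\mu.
\end{equation*}
A \emph{static solution} is a function $Q\in\HH$ with $LQ=F(Q)$. We call a solution $U$ on $\R$ \emph{non-radiative} if it is bounded in $\EE$ and
\begin{equation}\label{nonrad}
W(-t)\vec U(t)\wto0\text{ weakly in }\EE,\text{ as }t\to+\infty\text{ and as }t\to-\infty.
\end{equation}
Our main result is the following.

\begin{theorem}\label{Main1}
Let $p\in(1,3]$.

(a) (Rigidity) Every non-radiative solution of \eqref{eq1} is static.

(b) (Soliton resolution) Let $u$ be a solution on $[0,\infty)$ with $\sup_{t\geq0}\|\vec u(t)\|_{\EE}<\infty$. Then there is a free wave $\vec u_L(t)=W(t)\vec u_+$, $\vec u_+\in\EE$, with the following property. Every sequence $t_k\to\infty$ has a subsequence for which there are an integer $J\geq0$, nonzero static solutions $Q_1,\ldots,Q_J$, and isometries $g_{j,k}$ of $\H^3$ such that
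\begin{equation}\label{res}
\lim_{k\to\infty}\Big\|\vec u(t_k)-\vec u_L(t_k)-\sum_{j=1}^J(Q_j\circ g_{j,k}^{-1},0)\Big\|_{\EE}=0.
\end{equation}
If $i\neq j$ then $d(g_{i,k}{\bf0},g_{j,k}{\bf0})\to\infty$, where ${\bf0}$ is the origin of $\H^3$. Moreover
\begin{equation}\label{quant}
E(u)=\frac12\|\vec u_+\|_{\EE}^2+\sum_{j=1}^JE(Q_j).
\end{equation}
\end{theorem}

The sequence $t_k$ is arbitrary. Thus the distance from $\vec u(t)-\vec u_L(t)$ to the set of well separated sums of static solutions tends to zero in continuous time, and $\|\partial_tu(t)-\partial_tu_L(t)\|_{L^2}\to0$. Part (a) rules out breathers, traveling waves, and elastic collisions of solitons.

For $p=3$, equation \eqref{eq1} is conformal to the cubic wave equation
\begin{equation}\label{cubic}
\partial_t^2u-\Delta_{\R^3}u=u^3
\end{equation}
inside a light cone, and static solutions correspond to self-similar ones. This leads to our second result. Let $u$ be a solution of \eqref{cubic} of class $H^1\times L^2$ in the cone $\{|x-x_0|<T-t,\ 0\leq t<T\}$. Let $B$ be the unit ball of $\R^3$, and define
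\begin{equation*}
w(s,y)=(T-t)\,u(t,x_0+(T-t)y),\qquad s=-\log(T-t),\quad y\in B.
\end{equation*}
A blow-up point $(T,x_0)$ is \emph{non-characteristic} if the solution exists in a backward cone with the same vertex and a strictly larger aperture. Merle and Zaag \cite{MZ1, MZ2} proved that at every such point there are $\ep_0>0$ and $K$ such that
\begin{equation}\label{MZ}
\ep_0\leq\|w(s)\|_{H^1(B)}+\|\partial_sw(s)\|_{L^2(B)}\leq K\qquad\text{ for all large }s.
\end{equation}

\begin{theorem}\label{Main2}
Assume that \eqref{MZ} holds. Then every sequence $s_k\to\infty$ has a subsequence along which
\begin{equation*}
(w(s_k),\partial_sw(s_k))\to(w_\infty,0)\quad\text{ in }H^1(B)\times L^2(B).
\end{equation*}
The limit $w_\infty$ is bounded and nonzero, and $(T-t)^{-1}w_\infty((x-x_0)/(T-t))$ solves \eqref{cubic} in the cone.
\end{theorem}

Some comments on the two theorems follow.

\begin{remark}
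Mancini and Sandeep \cite{MS} proved that there is a positive static solution $Q_0$, unique up to isometries, and that it is extremal for the inequality $\|u\|_{L^{p+1}}\leq C\|u\|_{\HH}$. For $p=3$ it is $\sqrt2/\ch r$, and the self-similar solutions of \cite{BBMW} give infinitely many other static solutions. A static solution that changes sign has energy at least $2E(Q_0)$, as one sees by testing the equation with its positive and negative parts. So if $E(u)<2E(Q_0)$ in Theorem \ref{Main1} (b), then either $u$ scatters, or $\vec u-\vec u_L$ converges to the family $(\pm Q_0\circ g,0)$.
\end{remark}

\begin{remark}
Below the conformal power, the Lyapunov functional in the variables $(s,y)$ dissipates throughout $B$, which forces limits to be stationary; see \cite{MZ3} for the complete analysis in one dimension. For \eqref{cubic} it dissipates only on $\partial B$, and the point of Theorem \ref{Main2} is that this suffices. Earlier work on self-similar behavior for \eqref{cubic} includes the stability of the ODE blow-up \cite{DS} and the radial solutions constructed in \cite{DN}. We do not know of an earlier result of this kind for general data.
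\end{remark}

\begin{remark}
Both theorems give convergence to a set. The static solutions are not classified, and we do not prove that the limits are independent of the subsequence. As in \cite{DJKM}, boundedness in $\EE$ is a hypothesis of Theorem \ref{Main1} (b).
\end{remark}

The proofs use two geometric facts, in a way that is modeled on \cite{IS}. The first is the Kunze--Stein inequality \cite{KS} for radial kernels, which on $\H^3$ reads
\begin{equation}\label{KS}
\|f\ast K\|_{L^2}\leq\|f\|_{L^2}\int_{\H^3}|K|\,\frac{r}{\sh r}\,d\mu.
\end{equation}
The wave propagator at time $t>0$ is convolution with a positive measure of mass $\sh t$, yet its norm on $L^2$ is only $t$. As a result it decays exponentially from $L^{a'}$ to $L^a$, even for $a$ close to $2$. In \cite{IS} the gain in \eqref{KS} removes the long range effects of small powers. We use it to show that a non-radiative solution, however large, is confined to a strictly timelike cone:
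\begin{equation}\label{conf}
|U(t,x)|\leq C\min\big(1,e^{-\delta(r-c_0|t|)}\big)\qquad\text{ for some }c_0<1,\ \delta>0.
\end{equation}

The second fact is that the distance function $r$ has bounded gradient, while its Hessian along spheres does not degenerate at infinity. In \cite{IS} this is behind a Morawetz inequality, which relies on the defocusing sign. We use the same commutator after conjugating $P$ by an exponential weight. The outcome is a Carleman inequality,
\begin{equation*}
\tau^{3/2}\|e^{\tau\varphi}v\|_{L^2(\R\times\H^3)}\leq C\|e^{\tau\varphi}Pv\|_{L^2(\R\times\H^3)},\qquad\varphi=r-c\sqrt{t^2+T^2},\quad c<1,
\end{equation*}
for which the sign of the nonlinearity is irrelevant. Together with \eqref{conf} it gives $U(t+h)=U(t)$.

Several other ideas are borrowed. The reduction of soliton resolution to the rigidity of non-radiative solutions is due to Duyckaerts, Kenig and Merle \cite{DKM1, DKM2}. Raising an exponential decay rate step by step, and then excluding superexponential decay, is the scheme of Froese and Herbst \cite{FH}; see \cite{Ma, ASS} for unique continuation from infinity on hyperbolic manifolds and for waves. The pairing of the past and future Duhamel formulas in section \ref{proofMain} follows \cite{Tao}.

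Section \ref{prelim} sets up notation and collects facts about $\HH$ and the linear flow. Section \ref{Disp} contains the dispersive estimates and the proof of \eqref{conf}, see Proposition \ref{Confine}. Section \ref{Carl} contains the Carleman inequality and the resulting uniqueness statement, see Proposition \ref{Unique}. Theorem \ref{Main1} is proved in section \ref{proofMain} and Theorem \ref{Main2} in section \ref{proofBlow}.

\section{Preliminaries}\label{prelim}

Implicit constants may depend on $p$ and on the solution under consideration. We write $\|\cdot\|_q$ for the norm of $L^q(\H^3)$, and we fix the exponents
\begin{equation*}
b=\frac{6}{4-p}\in(2,6],\qquad b'=\frac6{p+2},\qquad\theta=1-\frac2b=\frac{p-1}3\in\Big(0,\frac23\Big].
\end{equation*}
Note that $pb'\in(2,6)$. A \emph{frame} is a sequence $(g_k)$ of isometries of $\H^3$.

\subsection{The energy space}
In polar coordinates $(r,\omega)$ about ${\bf0}$ we have $d\mu=(\sh r)^2\,drd\omega$. Fix an orthonormal basis of $L^2(\S^2)$ made of real spherical harmonics. For an element $Y$ of degree $\ell$, let
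\begin{equation*}
v_Y(r)=\sh r\int_{\S^2}v(r,\omega)Y(\omega)\,d\omega,\qquad\Lambda(r)=\frac{\ell(\ell+1)}{(\sh r)^2}.
\end{equation*}
Then $(Lv)_Y=-\partial_r^2v_Y+\Lambda v_Y$, and
\begin{equation}\label{polar}
\|v\|_2^2=\sum_Y\int_0^\infty v_Y^2\,dr,\qquad\|v\|_{\HH}^2=\sum_Y\int_0^\infty\big(|\partial_rv_Y|^2+\Lambda v_Y^2\big)\,dr.
\end{equation}

The space $\HH$ is not contained in $L^2$, but the Poincar\'e--Sobolev inequality \cite{MS} gives
\begin{equation}\label{PS}
\|u\|_q\leq C_q\|u\|_{\HH}\qquad\text{ for }q\in(2,6].
\end{equation}
Let $\beta$ be a Busemann function, so that $|\nabla\beta|=1$ and $\Delta\beta=2$. Integration by parts shows that $\|u\|_{\HH}=\|\nabla u+u\nabla\beta\|_2$. Therefore
\begin{equation}\label{grad}
|\nabla u|\leq|u|+h_u,\qquad\text{ where }\|h_u\|_2=\|u\|_{\HH}.
\end{equation}

\begin{lemma}\label{space}
(i) $\|F(u)\|_2+\|F(u)\|_{W^{1,b'}}\lesssim\|u\|_{\HH}^p$.

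(ii) If $a\in(2,4]$, $R\in\R$ and $\rho>0$, then $\int_{R<r<R+\rho}|u|^a\,d\mu\lesssim\rho\|u\|_{\HH}^a$.

(iii) If $u_k$ is bounded in $\HH$ and $u_k\circ g_k\wto0$ for every frame, then $\|u_k\|_q\to0$ for all $q\in(2,6)$.
\end{lemma}

\begin{proof}
By \eqref{grad}, $|\nabla F(u)|\lesssim|u|^p+|u|^{p-1}h_u$. Since $1/b'=(p-1)/6+1/2$ and $2p,\,pb'\in(2,6]$, part (i) follows from \eqref{PS}.

The function $(\sh r)^2$ is increasing. So for $u\in C_0^\infty$ and $R>0$,
\begin{equation*}
\int_{r=R}|u|^a\,d\sigma\leq a\int_{r>R}|u|^{a-1}|\nabla u|\,d\mu\lesssim\|u\|_a^a+\|u\|_{2a-2}^{a-1}\|h_u\|_2\lesssim\|u\|_{\HH}^a.
\end{equation*}
Integration in $R$ gives (ii).

For (iii), fix $q_1\in(2,q)$ and cover $\H^3$ by unit balls $B_i$ with bounded overlap. The Sobolev inequality and \eqref{grad} give $\|u\|_{L^q(B_i)}\lesssim\|h_u\|_{L^2(B_i)}+\|u\|_{L^{q_1}(B_i)}$. Hence
\begin{equation*}
\|u\|_q^q\lesssim\|u\|_{\HH}^{q_1}\sup_i\|u\|_{L^q(B_i)}^{q-q_1}.
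\end{equation*}
For $u=u_k$ the supremum tends to zero by Rellich's theorem.
\end{proof}

\subsection{The linear flow}
Let $S(t)=\sin(t\sqrt L)/\sqrt L$ and $C(t)=\cos(t\sqrt L)$. If $m$ is an even Schwartz function and $\check m(r)=(2\pi)^{-1}\int m(\lambda)e^{i\lambda r}\,d\lambda$, then the spherical inversion formula shows that $m(\sqrt L)$ is convolution with the radial kernel
\begin{equation}\label{kernel}
-\frac{\check m'(r)}{2\pi\sh r}.
\end{equation}
Similarly, we have Kirchhoff's formula
\begin{equation}\label{Kirch}
S(t)\phi(x)=\frac1{4\pi\sh t}\int_{d(x,y)=|t|}\phi(y)\,d\sigma(y).
\end{equation}

A \emph{test wave} is a solution of $P\zeta=0$ with data in $C_0^\infty\times C_0^\infty$. Such data are dense in $\EE$. A sphere meets a fixed ball in a set of bounded area. So by \eqref{Kirch} a test wave is supported in a shell $|r-|t||\leq C$, and
\begin{equation}\label{test}
\|\zeta(t)\|_q+\|\partial_t\zeta(t)\|_q\leq C_\zeta e^{-(1-2/q)|t|},\qquad q\in[2,\infty].
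\end{equation}
Using $q=\infty$ and density, we find that for all $\vec\phi,\vec\psi\in\EE$
\begin{equation}\label{disperse}
\lim_{|t|\to\infty}\sup_g\big|\langle(W(t)\vec\phi)\circ g,\vec\psi\rangle_{\EE}\big|=0,
\end{equation}
where $g$ ranges over all isometries. In particular, static solutions are non-radiative. If $u$ is a solution bounded in $\EE$ and $\zeta$ is a test wave, then \eqref{duh}, \eqref{test} and Lemma \ref{space} (i) give
\begin{equation}\label{pair}
\Big|\frac d{dt}\langle\vec u(t),\vec\zeta(t)\rangle_{\EE}\Big|=\big|\langle F(u(t)),\partial_t\zeta(t)\rangle\big|\leq C_\zeta\|u(t)\|_{\HH}^p\,e^{-\theta|t|}.
\end{equation}

Finally, fix an even Schwartz function $\psi\geq0$ such that $\psi(0)=0$, $\check\psi$ is supported in $[-1/3,1/3]$, and $\int_0^\infty\psi^3\,d\lambda/\lambda=1$. Let $\chi(\lambda)=\int_{|\lambda|}^\infty\psi(\nu)^3\,d\nu/\nu$. Since $\chi'=-\psi^3/\lambda$, the function $\chi$ is an even Schwartz function and $\check\chi$ is supported in $[-1,1]$. For $N\geq1$ let $\psi_N=\psi(\sqrt L/N)$ and $\chi_N=\chi(\sqrt L/N)$. Then
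\begin{equation}\label{LP}
I=\chi_N+\int_N^\infty\psi_M^3\,\frac{dM}M.
\end{equation}
By \eqref{kernel}, the kernels of $\psi_N$ and $\chi_N$ are supported in $r\leq1/N$ and bounded by $CN^3$. The kernel of $\psi_N$ has integral $\psi(i/N)=O(N^{-2})$. The mean of a function $G$ over spheres of radius $s$ differs from $G$ by at most $s\|\nabla G\|_q$ in $L^q$. It follows that
\begin{equation}\label{Bern}
\|\psi_NG\|_\infty\lesssim N^{3/q}\|G\|_q,\qquad\|\psi_NG\|_q\lesssim\min\big(\|G\|_q,N^{-1}\|G\|_{W^{1,q}}\big).
\end{equation}

\section{Dispersive estimates and confinement}\label{Disp}

The goal of this section is the following pointwise bound.

\begin{proposition}\label{Confine}
If $U$ is a non-radiative solution, then \eqref{conf} holds on $\R\times\H^3$ for some $c_0\in(0,1)$, $\delta>0$ and $C$.
\end{proposition}

The proof depends on dispersive estimates of the type found in \cite{Ta, APV}. We derive the versions we need by interpolating a pointwise kernel bound with an $L^2$ bound, as in \cite{IS}. For $q\in(2,\infty)$ let
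\begin{equation*}
\kappa_q(t)=(1+|t|)(\sh|t|)^{-(1-2/q)}.
\end{equation*}
This function is integrable near $0$ and decays exponentially.

\begin{lemma}\label{disp}
For $a\in(2,4)$, $N\geq1$, $t\neq0$ and $G,G'\in L^2$ we have
\begin{align}
\|S(t)G\|_a&\lesssim\kappa_a(t)\|G\|_{a'},\label{D1}\\
\|\psi_N^3S(t)G\|_\infty&\lesssim N^{-1/6}\kappa_b(t)\|G\|_{W^{1,b'}},\label{D2}\\
|\langle C(t)G,G'\rangle|&\lesssim\kappa_b(t)\|G\|_{b'}^{1-\theta}\|G\|_{W^{1,b'}}^\theta\|G'\|_{W^{1,b'}}.\label{D3}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{disp}]
Let $m\in\{\chi,\psi,\psi^3\}$ and $n(r)=N\check m(Nr)$. By \eqref{kernel}, the kernels of $m(\sqrt L/N)S(t)$ and $m(\sqrt L/N)C(t)$ are
\begin{equation*}
-\frac{n(r+t)-n(r-t)}{4\pi\sh r}\qquad\text{ and }\qquad-\frac{n'(r+t)+n'(r-t)}{4\pi\sh r}.
\end{equation*}
They are supported in $|r-|t||\leq1/N$. If $|t|\geq2/N$, then $\sh r\gtrsim\sh|t|$ on the support. If $|t|\leq2/N$, then the kernels are $O(N^2)$ and $O(N^3)$, because the numerators are odd in $r$. In both cases they are bounded by $CN/\sh|t|$ and $CN^2/\sh|t|$ respectively.

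On $L^2$ we have $\|C(t)\|\leq1$, $\|\psi_NS(t)\|\lesssim N^{-1}$ and $\|S(t)\|\leq|t|$; the last bound is \eqref{KS} for the measure in \eqref{Kirch}. With $\vartheta=1-2/q$, interpolation gives the following bounds from $L^{q'}$ to $L^q$, for $j=1,3$:
\begin{equation}\label{dyadic}
\begin{split}
&\|\chi_1S(t)\|+\|\chi_1C(t)\|\lesssim\kappa_q(t),\\
&\|\psi_N^jS(t)\|\lesssim N^{2\vartheta-1}\kappa_q(t),\qquad\|\psi_NC(t)\|\lesssim N^{2\vartheta}\kappa_q(t).
\end{split}
\end{equation}
For $q=a<4$ we have $2\vartheta<1$, so \eqref{D1} follows from \eqref{LP}.

For \eqref{D2} we write $\psi_N^3S(t)=\psi_N\cdot\psi_NS(t)\cdot\psi_N$ and use \eqref{Bern} and \eqref{dyadic} with $q=b$. The total power of $N$ is
\begin{equation*}
3/b+(2\theta-1)-1=(\theta-1)/2\leq-1/6.
\end{equation*}
In the same way,
\begin{equation*}
\begin{split}
|\langle\psi_N^3C(t)G,G'\rangle|&\lesssim N^{2\theta}\kappa_b(t)\|\psi_NG\|_{b'}\|\psi_NG'\|_{b'}\\
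&\lesssim N^{\theta-1}\kappa_b(t)\|G\|_{b'}^{1-\theta}\|G\|_{W^{1,b'}}^\theta\|G'\|_{W^{1,b'}},
\end{split}
\end{equation*}
and \eqref{D3} follows from \eqref{LP}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Confine}]
Letting $t_0\to\mp\infty$ in \eqref{duh} and using \eqref{nonrad}, we obtain the two formulas
\begin{equation}\label{nowaste}
U(t)=\int_0^\infty S(s)F(U(t\mp s))\,ds
\end{equation}
in the sense of distributions. By \eqref{D2} and Lemma \ref{space} (i), $\|\psi_N^3U(t)\|_\infty\lesssim N^{-1/6}$. Let $a=\min(p+1,3)$. Then \eqref{LP} gives, for all $N\geq1$,
\begin{equation}\label{point}
|U(t,x)|\lesssim N^{3/a}\|U(t)\|_{L^a(B(x,1))}+N^{-1/6}.
\end{equation}
In particular $U$ is bounded.

Let $m(t,R)=\|U(t)\|_{L^a(r>R)}$ for $R\in\R$. This quantity is bounded, by \eqref{PS}. Since $U$ is bounded and $p\geq a-1$, we have $|F(U)|^{a'}\lesssim|U|^a$. By \eqref{Kirch}, the restriction of $S(s)G$ to $\{r>R\}$ depends only on the restriction of $G$ to $\{r>R-s\}$. So \eqref{nowaste} and \eqref{D1} give, for either sign,
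\begin{equation}\label{causal}
m(t,R)\leq C_1\int_0^\infty\kappa_a(s)\,m(t\mp s,R-s)^{a-1}\,ds.
\end{equation}
Let $\delta_1=(1-2/a)/4$. Since $a>2$, we can fix $\ep>0$ so small that
\begin{equation}\label{eps}
C_1(2\ep)^{a-2}\int_0^\infty\kappa_a(s)e^{2\delta_1s}\,ds\leq1/8.
\end{equation}

We first find $c_0<1$ and $R_0$ such that
\begin{equation}\label{sub}
m(t,R_0+c_0|t|)\leq\ep\qquad\text{ for all }t\in\R.
\end{equation}
Choose $T_1$ so large that the range $s\geq T_1$ always contributes at most $\ep/4$ to the right-hand side of \eqref{causal}. By Lemma \ref{space} (ii), we can then choose $c_0\in(0,1)$ so close to $1$ that, for all $t$ and $R$,
\begin{equation}\label{shell}
m(t,R)\leq\ep\quad\Longrightarrow\quad m(t,R-(1-c_0)T_1)\leq2\ep.
\end{equation}
The set $U([-T_1,T_1])$ is compact in $L^a$. So there is $R_0$ such that $m(t,R_0-T_1)\leq\ep$ for $|t|\leq T_1$.

Let $R(t)=R_0+c_0t$. Suppose that $t\geq0$ and that $m(t',R(t'))\leq\ep$ for all $t'\in[-T_1,t]$; this is true for $t=0$. Since $R(t)-s=R(t-s)-(1-c_0)s$, the implication \eqref{shell} gives $m(t-s,R(t)-s)\leq2\ep$ for $s\in[0,T_1]$. Then \eqref{causal} and \eqref{eps} give $m(t,R(t))\leq\ep/2$. The function $t\mapsto m(t,R(t))$ is continuous, so \eqref{sub} holds for all $t\geq0$. The other sign in \eqref{causal} gives \eqref{sub} for $t\leq0$.

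Next let $n(\sigma)=\sup_tm(t,R_0+c_0|t|+\sigma)$. This function is bounded on $\R$, and $n(\sigma)\leq\ep$ for $\sigma\geq0$. Since $c_0|t|-s\geq c_0|t-s|-2s$, the inequality \eqref{causal} gives, for $\sigma\geq0$,
\begin{equation*}
n(\sigma)\leq C_1\ep^{a-2}\int_0^{\sigma/2}\kappa_a(s)\,n(\sigma-2s)\,ds+Ce^{-\delta_1\sigma}.
\end{equation*}
We multiply by $e^{\delta_1\sigma}$, take the supremum over $\sigma$ in a bounded interval $[0,\sigma_1]$, and absorb the integral using \eqref{eps}. Thus $n(\sigma)\lesssim e^{-\delta_1\sigma}$. At a point where $r=R_0+c_0|t|+\sigma+1$ with $\sigma\geq0$, we use \eqref{point} with $N=e^{\delta_1\sigma/2}$ and obtain $|U(t,x)|\lesssim e^{-\delta_1\sigma/12}$. This proves \eqref{conf}.
\end{proof}

\section{A Carleman inequality}\label{Carl}

In this section we prove a linear uniqueness statement that serves for both main theorems. Hypothesis \eqref{side} below says that each spherical harmonic component has zero Cauchy data at $r=\infty$.

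\begin{proposition}\label{Unique}
Let $v\in H^1_{\mathrm{loc}}(\R\times\H^3)$ be a real solution of $Pv=Vv$. Assume that
\begin{equation}\label{Vdec}
|V|\lesssim\min\big(1,e^{-\delta(r-c_0|t|)}\big)\qquad\text{ for some }c_0\in[0,1),\ \delta>0,
\end{equation}
and
\begin{equation}\label{apriori}
\sup_{t_0\in\R}\int_{t_0}^{t_0+1}\Big(\int_{\H^3}\frac{v^2}{(1+r)^2}\,d\mu+\int_{r<1}\big(|\partial_tv|^2+|\nabla v|^2\big)\,d\mu\Big)\,dt<\infty.
\end{equation}
Assume also that for every $Y$ the functions $f=v_Y$ and $H=(Vv)_Y-\Lambda f$ satisfy
\begin{equation}\label{side}
f(t,r)=-\frac12\int_0^\infty\int_{-s}^sH(t+s',r+s)\,ds'ds,\qquad r\geq1.
\end{equation}
Then $v=0$.
\end{proposition}

The integral in \eqref{side} converges absolutely by \eqref{Vdec} and \eqref{apriori}. The proposition is a consequence of the following inequality.

\begin{lemma}\label{Carleman}
Let $c\in(0,1)$ and $\tau_0>0$. There are $T\geq1$ and $C$ such that, with $\varphi=r-\eta(t)$ and $\eta(t)=c\sqrt{t^2+T^2}$,
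\begin{equation}\label{Car}
\tau^{3/2}\|e^{\tau\varphi}v\|_{L^2(\R\times\H^3)}\leq C\|e^{\tau\varphi}Pv\|_{L^2(\R\times\H^3)}
\end{equation}
for all $\tau\geq\tau_0$ and all $v$ with $e^{\tau\varphi}(|v|+|\partial_tv|+|\nabla v|+|Pv|)\in L^2$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{Carleman}]
Cutoff functions with bounded first and second derivatives reduce matters to compactly supported $v$. Convolutions in $t$ and with radial kernels in $x$ commute with $P$, so we may assume $v\in C_0^\infty$. By \eqref{polar} it suffices to treat one harmonic, with constants independent of $\ell$. In this proof, norms and integrals are taken over $\R\times(0,\infty)$, and $C$ depends only on $c$ and $\tau_0$.

Let $w=e^{\tau\varphi}v_Y$ and $G=e^{\tau\varphi}(Pv)_Y$. Then $w=O(r^{\ell+1})$ as $r\to0$, and $G=\mathcal Sw+\tau\mathcal Aw$, where
\begin{equation*}
\mathcal S=\partial_t^2-\partial_r^2+\Lambda-\tau^2(1-\eta'^2),\qquad\mathcal A=2\partial_r+2\eta'\partial_t+\eta''.
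\end{equation*}
We have $|\eta'|\leq c$, $|\eta''|\leq1/T$ and $|\eta''''|\leq C/T$. Since $\Lambda'=-2\Lambda\coth r$, integration by parts gives
\begin{equation*}
\begin{split}
\langle\mathcal Sw,2w_r\rangle&=\int_\R w_r(t,0)^2\,dt+2\iint\Lambda w^2\coth r,\\
\langle\mathcal Sw,2\eta'w_t+\eta''w\rangle&=\iint\Big(-2\eta''w_t^2-2\tau^2\eta'^2\eta''w^2+\frac12\eta''''w^2\Big).
\end{split}
\end{equation*}
The first line is the Morawetz identity for the weight $r$, and the geometry enters through the bound $\coth r\geq1$. Let $\mathcal N=\|w_t\|^2+\tau^2\|w\|^2$. Expanding $\|G\|^2$, we get
\begin{equation}\label{C1}
\|\mathcal Sw\|^2+\tau^2\|\mathcal Aw\|^2+4\tau\iint\Lambda w^2\leq\|G\|^2+C\tau T^{-1}\mathcal N.
\end{equation}

It remains to bound $\mathcal N$ by the left-hand side. Pairing $\mathcal Sw$ with $w$ gives
\begin{equation*}
\|w_t\|^2+\tau^2(1-c^2)\|w\|^2\leq\|w_r\|^2+\iint\Lambda w^2+\|\mathcal Sw\|\|w\|.
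\end{equation*}
The definition of $\mathcal A$ gives $\|w_r\|\leq c\|w_t\|+\|\mathcal Aw\|+T^{-1}\|w\|$. Since $c<1$, it follows that
\begin{equation*}
\mathcal N\leq C\Big(\iint\Lambda w^2+\|\mathcal Aw\|^2+\tau^{-2}\|\mathcal Sw\|^2+T^{-2}\mathcal N\Big).
\end{equation*}
With \eqref{C1} this yields $\mathcal N\leq C\tau^{-1}\|G\|^2+CT^{-1}\mathcal N$. For $T$ large we obtain $\tau\mathcal N\leq C\|G\|^2$, which implies \eqref{Car}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Unique}]
Fix $c\in(c_0,1)$ and $\tau_0=\delta/2$, and let $\varphi$ be as in Lemma \ref{Carleman}. Let $X_\tau$ be the space of functions $f$ with $e^{\tau\varphi}f\in L^2(\R\times\H^3)$. For $0<\tau\leq\tau_0$, \eqref{Vdec} gives
\begin{equation*}
e^{\tau\varphi}|V|\lesssim\exp\big(-\tau(c-c_0)|t|-\tau\,\big|r-c_0|t|\big|\,\big).
\end{equation*}
The right-hand side decays exponentially in $|t|+r$. By \eqref{apriori},
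\begin{equation}\label{base}
Vv\in X_\tau\qquad\text{ for all }\tau\in(0,\tau_0].
\end{equation}

We claim that
\begin{equation}\label{claim}
\text{if }\tau\geq\tau_0\text{ and }Vv\in X_\tau,\text{ then }\tau^{3/2}\|v\|_{X_\tau}\leq C\|Vv\|_{X_\tau},
\end{equation}
with the constant of Lemma \ref{Carleman}. By \eqref{base} and interpolation, $Vv\in X_\nu$ for all $\nu\in(0,\tau]$. Fix $Y$, and write $|\!|\!|f|\!|\!|_\nu$ for the norm of $e^{\nu\varphi}f$ in $L^2(\R\times[1,\infty))$. Differentiation of \eqref{side} gives
\begin{equation}\label{rays}
(f_t\mp f_r)(t,r)=\mp\int_0^\infty H(t\pm s,r+s)\,ds.
\end{equation}
If $|s'|\leq s$, then $\varphi(t+s',r+s)\geq\varphi(t,r)+(1-c)s$. So \eqref{side}, \eqref{rays} and Minkowski's inequality give, for $\nu>0$,
\begin{equation}\label{volterra}
|\!|\!|f|\!|\!|_\nu+|\!|\!|f_t|\!|\!|_\nu+|\!|\!|f_r|\!|\!|_\nu\leq C_\nu\big(|\!|\!|(Vv)_Y|\!|\!|_\nu+|\!|\!|\Lambda f|\!|\!|_\nu\big).
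\end{equation}
On $\{r\geq1\}$ we have $\Lambda\leq C_\ell e^{-2r}$, and $\varphi\leq r-c|t|$. Hence $|\!|\!|\Lambda f|\!|\!|_\nu<\infty$ for $\nu\in(0,1]$, by \eqref{apriori}, and $|\!|\!|\Lambda f|\!|\!|_\nu\leq C_\ell|\!|\!|f|\!|\!|_{\nu-1}$ for $\nu>1$. After finitely many steps, the left-hand side of \eqref{volterra} is seen to be finite for $\nu=\tau$.

On $\{r<1\}$ we have $e^{\tau\varphi}\leq C_\tau e^{-c\tau|t|}$, and \eqref{apriori} applies. Thus the component $f(t,r)Y(\omega)/\sh r$ of $v$ satisfies the hypothesis of Lemma \ref{Carleman}. The bounds just obtained depend on $\ell$, but the constant in \eqref{Car} does not. Summing the square of \eqref{Car} over $Y$ proves \eqref{claim}.

By \eqref{Vdec}, $|V|\lesssim e^{-\delta\varphi}$. So $v\in X_\tau$ implies $Vv\in X_{\tau+\delta}$. Starting from \eqref{base} and using \eqref{claim} repeatedly, we see that $v\in X_\tau$ for $\tau=\tau_0+j\delta$, $j=0,1,2,\ldots$, and that
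\begin{equation*}
\tau^{3/2}\|v\|_{X_\tau}\leq C\|V\|_{L^\infty}\|v\|_{X_\tau}.
\end{equation*}
For large $j$ this forces $v=0$.
\end{proof}

\section{Proof of the main theorem}\label{proofMain}

\subsection{Rigidity}
Let $U$ be non-radiative, fix $h\in\R$, and set $v(t)=U(t+h)-U(t)$. Then $Pv=Vv$ with
\begin{equation*}
|V(t)|\leq p\max\big(|U(t+h)|,|U(t)|\big)^{p-1},
\end{equation*}
so \eqref{Vdec} follows from Proposition \ref{Confine}. Since $v(t)=\int_t^{t+h}\partial_tU\,dt'$ is bounded in $L^2$, the pair $\vec v$ is bounded in $H^1\times L^2$. This gives \eqref{apriori}. Also, $W(-t)\vec v(t)\wto0$ as $t\to\pm\infty$.

We check \eqref{side}. The function $f=v_Y$ is bounded in $H^1(0,\infty)$, its time derivative is bounded in $L^2(0,\infty)$, and $f_{tt}-f_{rr}=H$. Let $\gamma\in C_0^\infty(\R)$, and for large $t$ let $z=\gamma(r-t)Y(\omega)/\sh r$. Then $Pz=\Lambda z$ has $L^2$ norm $O(e^{-2t})$, so $W(-t)\vec z(t)$ converges strongly in $\EE$. Therefore $\langle\vec v(t),\vec z(t)\rangle_{\EE}\to0$ as $t\to+\infty$. By \eqref{polar} this means that
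\begin{equation*}
\int(f_t-f_r)(t,r)\,\gamma'(r-t)\,dr\to0.
\end{equation*}
The functions $\gamma'$ are dense in $L^2(\R)$. Hence, for fixed $t$, the function $r\mapsto(f_t-f_r)(t+s,r+s)$ tends weakly to zero as $s\to\infty$.

The derivative of this function in $s$ is $H(t+s,r+s)$. By \eqref{Vdec}, the norm of this derivative in $L^2$ of a bounded interval of $r\geq1$ decays exponentially in $s$. Integrating in $s$, we obtain \eqref{rays} with the upper signs. The same argument with $t\to-\infty$ gives the lower signs. Thus
\begin{equation*}
f_r(t,r)=\frac12\int_0^\infty\big[H(t+s,r+s)+H(t-s,r+s)\big]\,ds.
\end{equation*}
Since $f(t)\in H^1(0,\infty)$ vanishes at infinity, integration in $r$ gives \eqref{side}.

Proposition \ref{Unique} now shows that $v=0$. As $h$ is arbitrary, $U$ is static. This proves part (a).

\subsection{Soliton resolution}
Let $u$ be as in part (b). By \eqref{pair} and the density of test waves, $W(-t)\vec u(t)$ has a weak limit $\vec u_+$ as $t\to\infty$. Let $\vec u_L(t)=W(t)\vec u_+$ and $\vec v=\vec u-\vec u_L$, so that
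\begin{equation}\label{vweak}
W(-t)\vec v(t)\wto0\qquad\text{ as }t\to+\infty.
\end{equation}

\begin{lemma}\label{limits}
Let $t_k\to\infty$ and let $(g_k)$ be a frame. There are a subsequence and a static solution $Q$, possibly zero, such that $\vec u(t_k+t)\circ g_k\wto(Q,0)$ for every $t\in\R$.
\end{lemma}

\begin{proof}
Let $u_k(t)=u(t_k+t)\circ g_k$. The functions $\vec u_k$ are bounded in $\EE$ and equicontinuous in the weak topology. So along a subsequence $\vec u_k(t)\wto\vec U(t)$ for every $t$. By Rellich's theorem and Lemma \ref{space} (i), $F(u_k(t))\wto F(U(t))$ in $L^2$. We can therefore pass to the limit in \eqref{duh}, and $U$ is a solution on $\R$ that is bounded in $\EE$.

Let $\zeta$ be a test wave and $I_k(t)=\langle\vec u_k(t),\vec\zeta(t)\rangle_{\EE}$ for $t\geq-t_k$. By \eqref{pair}, $|I_k'(t)|\leq C_\zeta e^{-\theta|t|}$ uniformly in $k$. At the two ends,
\begin{equation*}
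I_k(-t_k)=\langle(W(t_k)\vec u(0))\circ g_k,\vec\zeta(0)\rangle_{\EE},\qquad I_k(+\infty)=\langle(W(t_k)\vec u_+)\circ g_k,\vec\zeta(0)\rangle_{\EE}.
\end{equation*}
Both tend to zero by \eqref{disperse}. Hence $|\langle\vec U(t),\vec\zeta(t)\rangle_{\EE}|\leq C_\zeta e^{-\theta|t|}$ for all $t$. So $U$ is non-radiative, and it is static by part (a).
\end{proof}

Fix a sequence $t_k\to\infty$; we pass to subsequences without changing notation. We extract the solitons one at a time, and write $Q_{j,k}=Q_j\circ g_{j,k}^{-1}$. Suppose that $J\geq0$ static solutions have been found, with mutually divergent frames, and that
\begin{equation*}
\rho_k^J=u(t_k)-\sum_{j\leq J}Q_{j,k}
\end{equation*}
satisfies $\rho_k^J\circ g_{j,k}\wto0$ for $j\leq J$. If $\rho_k^J\circ g_k\wto0$ for every frame, we stop. Otherwise there is a frame $(g_{J+1,k})$ along which $\rho_k^J\circ g_{J+1,k}\wto Q_{J+1}\neq0$.

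The new frame diverges from the previous ones, because the isometries that move ${\bf0}$ by a bounded distance form a relatively compact set. The previous solitons therefore tend weakly to zero in the new frame. So $Q_{J+1}$ is the weak limit of $u(t_k)\circ g_{J+1,k}$, and it is static by Lemma \ref{limits}. Moreover
\begin{equation*}
\|\rho_k^{J+1}\|_{\HH}^2=\|\rho_k^J\|_{\HH}^2-\|Q_{J+1}\|_{\HH}^2+o(1).
\end{equation*}
A nonzero static solution satisfies $\|Q\|_{\HH}^2=\|Q\|_{p+1}^{p+1}\lesssim\|Q\|_{\HH}^{p+1}$, so its norm is bounded below. The process thus stops at some finite $J$.

For fixed $s$, Lemma \ref{limits} shows that $u(t_k+s)-u(t_k)$ tends weakly to zero in every frame. By Lemma \ref{space} (iii),
\begin{equation}\label{Lq}
\Big\|u(t_k+s)-\sum_{j\leq J}Q_{j,k}\Big\|_q\to0\qquad\text{ for all }s\in\R,\ q\in(2,6).
\end{equation}

It remains to prove that $\vec R_k=\vec v(t_k)-\sum_j(Q_{j,k},0)$ tends to zero in $\EE$. Let
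\begin{equation*}
G_k(s)=\mathbf1_{\{s\geq-t_k\}}F(u(t_k+s))-\sum_{j\leq J}F(Q_{j,k}).
\end{equation*}
By Lemma \ref{space} (i), $G_k(s)$ is bounded in $L^2\cap W^{1,b'}$, uniformly in $k$ and $s$. By \eqref{Lq} with $q=pb'$ and the divergence of the frames, $\|G_k(s)\|_{b'}\to0$ for every $s$. Using \eqref{duh}, \eqref{vweak}, and the fact that each $Q_{j,k}$ is non-radiative, we have
\begin{equation*}
\begin{split}
\vec R_k&=-\int_0^\infty W(-s)(0,G_k(s))\,ds,\\
\vec R_k-W(t_k)\vec v(0)&=\int_{-\infty}^0W(-s')(0,G_k(s'))\,ds'.
\end{split}
\end{equation*}
Here the integrals are weak limits of integrals over bounded intervals. We pair the two formulas, taking the limits one after the other, and obtain
\begin{equation*}
\|\vec R_k\|_{\EE}^2-\langle\vec R_k,W(t_k)\vec v(0)\rangle_{\EE}=-\int_{-\infty}^0\int_0^\infty\langle C(s-s')G_k(s),G_k(s')\rangle\,dsds'.
\end{equation*}
By \eqref{D3}, the integrand is bounded by $C\kappa_b(s-s')\|G_k(s)\|_{b'}^{1-\theta}$. Since $\int_0^\infty t\,\kappa_b(t)\,dt<\infty$, the right-hand side tends to zero by dominated convergence. The inner product on the left tends to zero by \eqref{vweak} and \eqref{disperse}. This proves \eqref{res}.

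The terms in \eqref{res} are asymptotically orthogonal in $\EE$, by \eqref{disperse} and the divergence of the frames. Together with \eqref{Lq} for $q=p+1$ and the conservation of energy, this gives \eqref{quant}. The proof of Theorem \ref{Main1} is complete.

\section{Blow-up for the cubic wave equation}\label{proofBlow}

In this section we prove Theorem \ref{Main2}. After a translation, a time reversal and a rescaling, $u$ solves \eqref{cubic} in $\{|x|<t\leq1\}$, and $w(s,y)=t\,u(t,ty)$ with $t=e^{-s}$. Let $B_t=\{|x|<t\}$. The upper bound in \eqref{MZ} becomes
\begin{equation}\label{typeI}
t^{-1}\|u(t)\|_{L^2(B_t)}+\|\nabla_{t,x}u(t)\|_{L^2(B_t)}\lesssim t^{-1/2}.
\end{equation}
With $\lambda_k=e^{-s_k}$, the functions $u_k(t,x)=\lambda_ku(\lambda_kt,\lambda_kx)$ satisfy \eqref{cubic} and \eqref{typeI} for $t\leq1/\lambda_k$.

\subsection{Compactness}
We use Kirchhoff's formula on $\R^3$, in the spirit of J\"orgens \cite{Jo}. Write $u=u^0+u^1$, where $u^0$ is a free wave of finite energy on $\R^3$ and
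\begin{equation*}
u^1(t,x)=\int_0^{1-t}\frac1{4\pi\rho}\int_{|x'-x|=\rho}u(t+\rho,x')^3\,d\sigma(x')\,d\rho.
\end{equation*}
The sphere in this formula lies in $B_{t+\rho}$. The trace inequality $\|\phi\|_{L^4(\Sigma)}\lesssim\|\nabla\phi\|_{L^2(\R^3)}$ holds with the same constant for all spheres $\Sigma$. We apply it to an extension of $u(t+\rho)$ and use \eqref{typeI} and H\"older's inequality. This gives
\begin{equation}\label{Linfty}
|u^1(t,x)|\lesssim\int_0^\infty\rho^{-1/2}(t+\rho)^{-3/2}\,d\rho\lesssim t^{-1}.
\end{equation}

By \eqref{typeI} and the Arzel\`a--Ascoli theorem, along a subsequence $u_k(t)\to U(t)$ in $L^2(B_t)$ for every $t>0$. The rescalings of $u^0$ are $O(\lambda_k^{1/2})$ in $L^6$, and those of $u^1$ satisfy \eqref{Linfty}. Hence $|U|\lesssim1/t$ and $u_k(t)\to U(t)$ in $L^6(B_t)$. For $t<t_1$, the energy inequality in the cone gives
\begin{equation*}
\|\nabla_{t,x}(u_k-u_j)(t)\|_{L^2(B_t)}\leq Ct_1^{-1/2}+\int_t^{t_1}\|(u_k^3-u_j^3)(t')\|_{L^2(B_{t'})}\,dt'.
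\end{equation*}
We let $j,k\to\infty$ and then $t_1\to\infty$. It follows that $\vec u_k(t)\to\vec U(t)$ in $H^1(B_t)\times L^2(B_t)$ for every $t>0$. The limit $U$ solves \eqref{cubic} in the whole cone $\{|x|<t\}$ and satisfies \eqref{typeI}. It is nonzero, by the lower bound in \eqref{MZ}.

\subsection{Self-similarity of the limit}
Fix $\nu>0$ and let $U_\nu(t,x)=\nu U(\nu t,\nu x)$ and $z=U_\nu-U$. It remains to prove that $z=0$.

The function $w$ satisfies
\begin{equation*}
w_{ss}+2y\cdot\nabla w_s+3w_s=\operatorname{div}\big(\nabla w-(y\cdot\nabla w)y\big)-2w+w^3.
\end{equation*}
Multiplication by $w_s$ gives the identity of Merle and Zaag \cite{MZ1},
\begin{equation*}
\frac{d\mathcal L}{ds}=-\int_{\partial B}w_s^2\,d\sigma,\qquad\mathcal L=\int_B\Big(\frac{w_s^2+|\nabla w|^2-(y\cdot\nabla w)^2}2+w^2-\frac{w^4}4\Big)\,dy.
\end{equation*}
For solutions of class $H^1\times L^2$ we obtain, by approximation,
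\begin{equation*}
\|w(s+h)-w(s)\|_{L^2(\partial B)}^2\leq h\big(\mathcal L(s)-\mathcal L(s+h)\big),\qquad h>0.
\end{equation*}
The function $\mathcal L$ is monotone, and it is bounded by \eqref{MZ}. So the right-hand side tends to zero as $s\to\infty$. It follows that the trace of $z(t)$ on $\partial B_t$ vanishes for every $t>0$.

We now pass to the coordinates $(t,x)=e^\sigma(\ch r,\omega\sh r)$, as in \cite{Ta}, and set $v=e^\sigma z$. Then
\begin{equation*}
(\partial_\sigma^2+L)v=Vv\quad\text{ on }\R\times\H^3,\qquad V=e^{2\sigma}(U_\nu^2+U_\nu U+U^2).
\end{equation*}
The bound $|U|\lesssim1/t$ gives $|V|\lesssim(\ch r)^{-2}$ and $|v|\lesssim(\ch r)^{-1}$. Thus \eqref{Vdec} holds with $c_0=0$. The bound \eqref{apriori} follows from the estimate on $|v|$ and from \eqref{typeI}.

To check \eqref{side}, note that $f=v_Y=|x|\int z(t,|x|\omega)Y(\omega)\,d\omega$. As a function of $|x|\in(0,t)$, it vanishes at $|x|=t$. Its derivative is $O(t^{-1/2})$ in $L^2(0,t)$, by \eqref{typeI} and Hardy's inequality. Hence
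\begin{equation}\label{fdec}
|f(\sigma,r)|\lesssim\Big(\frac{t-|x|}t\Big)^{1/2}\lesssim e^{-r}.
\end{equation}
We integrate $f_{\sigma\sigma}-f_{rr}=H$ over the characteristic square $D_s$ with vertices $(\sigma,r)$, $(\sigma\pm s,r+s)$ and $(\sigma,r+2s)$. This gives
\begin{equation*}
f(\sigma,r)-f(\sigma+s,r+s)-f(\sigma-s,r+s)+f(\sigma,r+2s)=-\frac12\iint_{D_s}H.
\end{equation*}
Letting $s\to\infty$ and using \eqref{fdec}, we obtain \eqref{side}.

Proposition \ref{Unique} shows that $v=0$. So $U_\nu=U$ for all $\nu>0$, which means that $U(t,x)=t^{-1}w_\infty(x/t)$ with $w_\infty=U(1)$. The convergence $\vec u_k(1)\to\vec U(1)$ is then the conclusion of Theorem \ref{Main2}.

\begin{thebibliography}{99}

\bibitem{ASS} S. Alexakis, V. Schlue, and A. Shao, Unique continuation from infinity for linear waves, Adv. Math. 286 (2016).

\bibitem{APV} J.-P. Anker, V. Pierfelice, and M. Vallarino, The wave equation on hyperbolic spaces, J. Differential Equations 252 (2012).

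\bibitem{BD} V. Banica and T. Duyckaerts, Global existence, scattering and blow-up for the focusing NLS on the hyperbolic space, Dyn. Partial Differ. Equ. 12 (2015).

\bibitem{BBMW} P. Bizo\'n, P. Breitenlohner, D. Maison, and A. Wasserman, Self-similar solutions of the cubic wave equation, Nonlinearity 23 (2010).

\bibitem{BRS} N. Burq, G. Raugel, and W. Schlag, Long time dynamics for damped Klein--Gordon equations, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{DS} R. Donninger and B. Sch\"orkhuber, Stable self-similar blow up for energy subcritical wave equations, Dyn. Partial Differ. Equ. 9 (2012).

\bibitem{DJKM} T. Duyckaerts, H. Jia, C. Kenig, and F. Merle, Soliton resolution along a sequence of times for the focusing energy critical wave equation, Geom. Funct. Anal. 27 (2017).

\bibitem{DKM1} T. Duyckaerts, C. Kenig, and F. Merle, Classification of radial solutions of the focusing, energy-critical wave equation, Camb. J. Math. 1 (2013).

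\bibitem{DKM2} T. Duyckaerts, C. Kenig, and F. Merle, Soliton resolution for the radial critical wave equation in all odd space dimensions, Acta Math. 230 (2023).

\bibitem{DN} T. Duyckaerts and G. Negro, Global solutions with asymptotic self-similar behaviour for the cubic wave equation, Comm. Math. Phys. 405 (2024).

\bibitem{Fe} E. Feireisl, Finite energy travelling waves for nonlinear damped wave equations, Quart. Appl. Math. 56 (1998).

\bibitem{FH} R. Froese and I. Herbst, Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators, Comm. Math. Phys. 87 (1982).

\bibitem{IS} A. D. Ionescu and G. Staffilani, Semilinear Schr\"odinger flows on hyperbolic spaces: scattering in $H^1$, Math. Ann. 345 (2009).

\bibitem{JL} J. Jendrej and A. Lawrie, Soliton resolution for the energy-critical nonlinear wave equation in the radial case, Ann. PDE 9 (2023).

\bibitem{Jo} K. J\"orgens, Das Anfangswertproblem im Gro\ss en f\"ur eine Klasse nichtlinearer Wellengleichungen, Math. Z. 77 (1961).

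\bibitem{KS} R. A. Kunze and E. M. Stein, Uniformly bounded representations and harmonic analysis of the $2\times2$ real unimodular group, Amer. J. Math. 82 (1960).

\bibitem{LOS} A. Lawrie, S.-J. Oh, and S. Shahshahani, Equivariant wave maps on the hyperbolic plane with large energy, Math. Res. Lett. 24 (2017).

\bibitem{MS} G. Mancini and K. Sandeep, On a semilinear elliptic equation in $\H^n$, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 7 (2008).

\bibitem{Ma} R. Mazzeo, Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds, Amer. J. Math. 113 (1991).

\bibitem{MZ1} F. Merle and H. Zaag, Determination of the blow-up rate for a critical semilinear wave equation, Math. Ann. 331 (2005).

\bibitem{MZ2} F. Merle and H. Zaag, On growth rate near the blowup surface for semilinear wave equations, Int. Math. Res. Not. 2005, no. 19.

\bibitem{MZ3} F. Merle and H. Zaag, Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension, J. Funct. Anal. 253 (2007).

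\bibitem{Sh} R. Shen, On the energy-critical semi-linear shifted wave equation on the hyperbolic space, Differential Integral Equations 29 (2016).

\bibitem{SS} R. Shen and G. Staffilani, A semi-linear shifted wave equation on the hyperbolic spaces with application on a quintic wave equation on $\R^2$, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{Tao} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).

\bibitem{Ta} D. Tataru, Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation, Trans. Amer. Math. Soc. 353 (2001).

\bibitem{ZZZ} S. Zhang, J. Zheng, and Y. Zheng, Global well-posedness and scattering of energy-critical defocusing nonlinear Schr\"odinger equation on high-dimensional hyperbolic spaces, arXiv:2610.37077.

\end{thebibliography}

\end{document}
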